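\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}

\title{Generalized Bernoulli and Gaussian actions\\ with spectral gap contain a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-12mm}

\begin{abstract}
Let $G$ be a countable group acting on a set $X$ with no invariant mean.
We show that the orbits of every generalized Bernoulli shift over $X$
contain the orbits of a free action of the free group $\FF_2$.
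The same holds for Poisson and Gaussian actions with spectral gap.
We deduce that a generalized Bernoulli or Gaussian crossed product
without property $\Gamma$ contains the free group factor $L(\FF_2)$.
\end{abstract}

\section{Introduction}
\subsection{The measurable von Neumann problem}

Groups are countable, measure spaces are standard, and actions on them
preserve the measure. We ignore null sets.
We say that an action of $G$ on a probability space $(\Omega,\PP)$
\emph{contains $\FF_2$} if there is an essentially free action of the
free group $\FF_2$ on $(\Omega,\PP)$ whose orbits lie in the orbits of $G$.

The measurable von Neumann problem asks which actions of nonamenable
groups contain $\FF_2$; see \cite{GL} and \cite[Problem~28.14]{KM}.
Popa asked the parallel question of whether a nonamenable
$\mathrm{II}_1$ factor must contain $L(\FF_2)$.
See \cite[Section~1]{JW} for the history of both questions.

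Let $X$ be a nonempty countable $G$-set.
Let $(Z,\nu)$ be a probability space in which $\nu$ is not a point mass.
The \emph{generalized Bernoulli shift} is the action of $G$ on
$(Z^X,\nu^X)$ given by $(g\omega)(x)=\omega(g^{-1}x)$.
For $X=G$, it is the ordinary Bernoulli shift.

\begin{theorem}[Gaboriau--Lyons \cite{GL}, Bowen \cite{Bowen}]\label{thm:gl}
Every ordinary Bernoulli shift of a nonamenable group contains $\FF_2$.
The action of $\FF_2$ can be chosen ergodic.
\end{theorem}

Gaboriau and Lyons proved this for $Z=[0,1]$, and Bowen for every $Z$.
Bowen, Hoff and Ioana \cite{BHI} obtained a version for Bernoulli
extensions of equivalence relations.
In all these results, different points of an orbit carry independent labels.
This is not so for a generalized Bernoulli shift, where a whole coset of a
stabilizer shares one label. The conclusion can then fail.

\begin{theorem}[Jiang--Wu, {\cite[Theorems A and C]{JW}}]\label{thm:jw}
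Let $D$ be the set of dyadic rationals in $(0,1)$.
No generalized Bernoulli shift of Thompson's group $F$ over $D$ contains $\FF_2$.
The factor $L(F)$ does not contain $L(\FF_2)$.
\end{theorem}

The group $F$ is nonamenable by \cite{OpenAI}.
However, these examples have asymptotically invariant sequences.
We recall the terms.
A separable $\mathrm{II}_1$ factor $(M,\tau)$ has \emph{property $\Gamma$} if there are
unitaries $u_n\in M$ such that
\begin{equation}\label{eq:gamma}
 \sup_n|\tau(u_n)|<1,\qquad
 \|u_nx-xu_n\|_2\to0\quad(x\in M).
\end{equation}
An action is \emph{strongly ergodic} if no sequence of unitaries in
$L^\infty(\Omega)$ satisfies \eqref{eq:gamma} for $M=L^\infty(\Omega)\rtimes G$.
The factor $L(F)$ has property $\Gamma$, and the shifts in
Theorem~\ref{thm:jw} are not strongly ergodic.
Jiang and Wu point out that Popa's question remains open for factors
without property $\Gamma$ and for factors with property~(T)
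\cite[Section~1.1]{JW}.

We answer both questions under a spectral gap assumption for generalized
Bernoulli shifts and for two related constructions.
The \emph{Poisson suspension} of an action on a $\sigma$-finite space
$(X,\eta)$ is the action on the Poisson point process with intensity $\eta$.
Let $\sigma$ be an orthogonal representation on a separable real Hilbert space $H$.
Its \emph{Gaussian action} is the action on the centered Gaussian process
$(W(\xi))_{\xi\in H}$ with covariance $\langle\xi,\xi'\rangle$, where $g$ sends
$W(\xi)$ to $W(\sigma(g)\xi)$.
We assume $\eta\ne0$ and $H\ne0$.
A representation has \emph{spectral gap} if it has no sequence of almost
invariant unit vectors.

\begin{theorem}\label{thm:main}
Each of the following actions of a group $G$ contains $\FF_2$.
\begin{enumerate}
\item[\textup{(a)}] A generalized Bernoulli shift over a set $X$ that has no $G$-invariant mean.
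\item[\textup{(b)}] The Poisson suspension of an action on $(X,\eta)$ for which $L^2(X,\eta)$ has spectral gap.
\item[\textup{(c)}] The Gaussian action of a representation $\sigma$ for which $\sigma\otimes\sigma$ has spectral gap.
\end{enumerate}
\end{theorem}

There is no assumption on the stabilizers in (a), and no mixing assumption
in (b) or (c). The action of $G$ need not be free.
If $G$ has property~(T), every ergodic action of these three kinds
satisfies the hypothesis.

\begin{corollary}\label{cor:se}
Every strongly ergodic generalized Bernoulli shift or Gaussian action
contains $\FF_2$.
\end{corollary}

\begin{corollary}\label{cor:popa}
Let $M$ be a separable $\mathrm{II}_1$ factor without property $\Gamma$.
Suppose that one of the following holds.
\begin{enumerate}
\item[\textup{(i)}] $M=P^{\otimes X}\rtimes G$, where $P\ne\mathbb C$ is a tracial von Neumann
algebra and all orbits of $G$ on $X$ are infinite.
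\item[\textup{(ii)}] $M$ is the crossed product of a Gaussian action.
\end{enumerate}
Then $M$ contains $L(\FF_2)$.
\end{corollary}

Case (i) includes the generalized Bernoulli crossed products.
It also includes the group factors of the permutational wreath products
$A^{(X)}\rtimes G$ with $A\ne1$ and infinite orbits.

We do not settle Popa's question for arbitrary factors without property $\Gamma$.
We also do not claim that our action of $\FF_2$ is ergodic.
Apart from ergodicity, the case $X=G$ of Theorem~\ref{thm:main}
gives a short proof of Theorem~\ref{thm:gl}.

\subsection{Rare events and free groups}

Let $G$ act on $(\Omega,\PP)$, and let $\pi$ be an orthogonal representation of $G$.
We say that the action has \emph{rare events controlled by $\pi$} if there is an
integer $C\ge1$ with the following property.
For arbitrarily small $p>0$, there are an event $B\subseteq\Omega$ with $\PP(B)=p$
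and a vector $v$ such that the function $\varphi(g)=\langle\pi(g)v,v\rangle$
satisfies two conditions.
\begin{enumerate}
\item[(R1)] We have $\varphi\ge0$ and $1\le\|v\|\le C\log(1/p)$.
\item[(R2)] If $g_1,\ldots,g_L\in G$ satisfy
$\varphi(g_t^{-1}g_u)\le4^{t-u}$ for all $t<u$, then
\[
 \PP(g_1B\cap\cdots\cap g_LB)\le(Cp)^L.
\]
\end{enumerate}
Thus a hypothesis on pairs of translates of $B$ bounds the probability of an
intersection of any length.

\begin{proposition}\label{prop:free}
Suppose that an ergodic action has rare events controlled by a representation
with spectral gap. Then the action contains $\FF_2$.
\end{proposition}

Section~\ref{sec:free} contains the proof.
We open each edge of a Cayley graph when a translate of $B$ occurs.
We then remove an edge from every minimal open path on which the hypothesis of (R2) fails.
By minimality, (R2) still applies to all but one edge of such a path.
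This lets us show that few edges are removed, even though the edges are dependent.
What remains is a forest of large average degree.

The use of percolation for this problem is due to Gaboriau and Lyons \cite{GL}.
Counting open paths by the spectral radius goes back to
Benjamini and Schramm \cite{BS}.
Passing to a power of the generating set is the device of
Pak and Smirnova-Nagnibeda \cite{PS}.
The removal step is a form of the deletion method of Erd\H{o}s \cite{Erdos}.

\subsection{Bernoulli, Poisson and Gaussian actions}

The next proposition needs no spectral gap.

\begin{proposition}\label{prop:rare}
The following actions have rare events controlled by $\pi$.
\begin{enumerate}
\item[\textup{(a)}] A generalized Bernoulli shift over an infinite set $X$, with $\pi$ the representation on $\ell^2(X)$.
\item[\textup{(b)}] A Poisson suspension with $\eta(X)=\infty$, with $\pi$ the representation on $L^2(X,\eta)$.
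\item[\textup{(c)}] The Gaussian action of $\sigma$, with $\pi=\sigma\otimes\sigma$.
\end{enumerate}
\end{proposition}

It is proved in Section~\ref{sec:rare}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each case, the representation $\pi$ of Proposition~\ref{prop:rare} has spectral gap.
In case (a), this is because almost invariant unit vectors in $\ell^2(X)$
yield an invariant mean.
In particular $\pi$ has no nonzero invariant vector.
So $X$ is infinite in (a), and $\eta(X)=\infty$ in (b).
The absence of invariant vectors for $\pi$ is also the standard criterion for
ergodicity in all three cases.
Now apply Propositions \ref{prop:rare} and \ref{prop:free}.
\end{proof}

To pass to the corollaries, we need the following fact.
For generalized Bernoulli shifts, it is due to Kechris and Tsankov \cite{KT}.
We give the short argument in Section~\ref{sec:gamma}.

\begin{proposition}\label{prop:gamma}
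\begin{enumerate}
\item[\textup{(i)}] Let $P$ and $X$ be as in Corollary~\ref{cor:popa}.
If $X$ has an invariant mean, then $P^{\otimes X}$ contains unitaries
satisfying \eqref{eq:gamma} for $M=P^{\otimes X}\rtimes G$.
\item[\textup{(ii)}] If $\sigma\otimes\sigma$ does not have spectral gap,
then the Gaussian action of $\sigma$ is not strongly ergodic.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Corollary~\ref{cor:se}]
If a generalized Bernoulli shift is ergodic, all orbits on $X$ are infinite.
So the corollary follows from Proposition~\ref{prop:gamma}, with $P=L^\infty(Z)$,
and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:popa}]
In case (i), the set $X$ has no invariant mean by Proposition~\ref{prop:gamma}.
A nontrivial projection of $P$ gives an inclusion
$L^\infty(\{0,1\}^X)\rtimes G\subseteq M$.
In case (ii), the same proposition shows that $\sigma\otimes\sigma$ has spectral gap.
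By Theorem~\ref{thm:main}, in both cases $M\supseteq L^\infty(\Omega)\rtimes G$
for an action that contains $\FF_2$.

Let $T$ be a generator of the action of $\FF_2$.
Choose a partition $\Omega=\bigsqcup_g\Omega_g$ with $T=g$ on $\Omega_g$.
Then $\sum_gu_g1_{\Omega_g}$ is a unitary, where the $u_g$ are the canonical
unitaries of the crossed product.
A nontrivial reduced word in the two resulting unitaries has the same form,
and the corresponding transformation has no fixed points.
Hence its trace is $0$.
So the two unitaries generate $L(\FF_2)$.
\end{proof}

Theorem~\ref{thm:main} also shows where counterexamples can occur.
A $G$-set is \emph{hereditarily amenable} if every orbit of every subgroup $K$
has a $K$-invariant mean \cite{JMMdS}.

\begin{corollary}\label{cor:her}
If a generalized Bernoulli shift over $X$ does not contain $\FF_2$,
then $X$ is hereditarily amenable.
\end{corollary}

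\begin{proof}
Suppose that an orbit $X'$ of a subgroup $K$ has no $K$-invariant mean.
Then the shift of $K$ on $Z^{X'}$ contains $\FF_2$.
The two generators are given piecewise by elements of $K$, so they lift to $Z^X$.
A lift of a free action is free.
\end{proof}

One cannot replace hereditary amenability here by the stronger notion of
extensive amenability of \cite{JMMdS}.
Indeed, the action of $F$ on $D$ is not extensively amenable \cite{KL},
and Theorem~\ref{thm:jw} applies to it.

\section{Proof of Proposition \ref{prop:free}}\label{sec:free}

Let $\pi$ and $C$ be as in the definition of rare events, and put $N=7C^2$.
We construct an invariant random forest whose edges have $N$ colors.
The main step is Lemma~\ref{lem:few}, which bounds the number of removed edges.
Two of the colors then give the two generators of $\FF_2$.

\bigskip
\noindent\emph{Choosing the generators.}
By spectral gap, there are a finite set $Q\subseteq G$ and $\varepsilon>0$ such that every
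unit vector is moved at least $\varepsilon$ by some element of $Q$.
Form a list of length $m_0=4|Q|$ from the elements of $Q$, their inverses,
and $2|Q|$ copies of $1$.
Let $\mu_0$ be the distribution of a uniformly chosen term.
The operator $\pi(\mu_0)=\sum_g\mu_0(g)\pi(g)$ is positive, and its norm is at most
some $\rho_0\in(0,1)$.

Take $p$ small, with $B$, $v$ and $\varphi$ as in (R1) and (R2).
Let $k$ be the largest integer with $m_0^k\le1/p$. Put
\[
 \mu=\mu_0^{*k},\qquad \rho=\rho_0^k,\qquad r=\lceil4/(m_0^kp)\rceil.
\]
The measure $\mu$ is symmetric, and $\|\pi(\mu)\|\le\rho$.
Since $k\ge\log(1/p)/\log m_0-1$, condition (R1) gives
\begin{equation}\label{eq:small}
 \rho\le\rho\|v\|^2\longrightarrow0\qquad(p\to0).
\end{equation}

Let $I=I_1\sqcup\cdots\sqcup I_N$, where each $I_j$ has $rm_0^k$ elements.
For each $j$, let $(s_i)_{i\in I_j}$ run $r$ times through the $m_0^k$
products of $k$ terms of our list.
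Write $m=|I|$ and $d=mp$. Then
\begin{equation}\label{eq:degree}
 4\le|I_j|\,p\le5,\qquad d\le5N,\qquad
 \sum_{i\in I}\bigl(\pi(s_i)+\pi(s_i^{-1})\bigr)=2m\,\pi(\mu).
\end{equation}

\medskip
\noindent\emph{Opening edges.}
Consider the graph with vertex set $G$ and edge set $G\times I$.
The edge $(g,i)$ is directed from $g$ to $gs_i$, and it has color $j$ if $i\in I_j$.
Loops and multiple edges are allowed.
The group $G$ acts on this graph by left multiplication.

Let $(h_i)_{i\in I}$ be elements of $G$, to be chosen in Lemma~\ref{lem:few}.
Give the edge $e=(g,i)$ the label $\lambda(e)=gh_i$.
We say that $e$ is \emph{open} at $\omega\in\Omega$ if $\omega\in\lambda(e)B$.
Each edge is open with probability $p$.

A \emph{path} may traverse edges in either direction, but may not backtrack.
Thus paths starting at $1$ correspond to reduced words in the letters
$i^{+}$ and $i^{-}$ for $i\in I$.
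A path is open if all its edges are open.
A path with edges $e_1,\ldots,e_L$ is \emph{good} if
\[
 \varphi\bigl(\lambda(e_t)^{-1}\lambda(e_u)\bigr)\le4^{t-u}\qquad(t<u).
\]
Otherwise it is \emph{bad}.
These notions do not depend on $\omega$ and are invariant under $G$.
By (R2), a good path of length $L$ is open with probability at most $(Cp)^L$.

A bad path is \emph{minimal} if all its proper subpaths are good.
Every bad path contains a minimal one. Put
\[
 \Delta=\sum_\gamma\PP(\gamma\text{ is open}),
\]
where $\gamma$ runs over the minimal bad paths starting at $1$.

\begin{lemma}\label{lem:few}
If $p$ is small enough, the elements $h_i$ can be chosen so that $\Delta\le1$.
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_L$ be a minimal bad path. Then $L\ge2$.
Its first $L-1$ edges form a good path, so it is open with probability at most $(Cp)^{L-1}$.
The only pair that violates the definition of a good path is $e_1,e_L$.
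So $4^{L-1}\varphi(\lambda(e_1)^{-1}\lambda(e_L))>1$.
Since $\varphi\ge0$, we obtain
\begin{equation}\label{eq:delta}
 \Delta\le\sum_{L\ge2}(4Cp)^{L-1}\Sigma_L,\qquad
 \Sigma_L=\sum\varphi\bigl(\lambda(e_1)^{-1}\lambda(e_L)\bigr).
\end{equation}
The last sum is over all paths of length $L$ starting at $1$.

Fix $n$ with $m\rho^n\le\rho$.
Choose the $h_i$ independently with distribution $\mu^{*n}$,
and write $\EE_h$ for the expectation over this choice.
We estimate $\EE_h\Sigma_L$.

Suppose that the first letter of a path is $i^{\pm}$ and the last is $l^{\pm}$. Then
\[
 \lambda(e_1)^{-1}\lambda(e_L)=h_i^{-1}\,a\,w\,b\,h_l.
\]
Here $w$ is the product of the $L-2$ middle steps.
The element $a$ is $s_i$ or $1$ according as the first letter is $i^+$ or $i^-$.
The element $b$ is $1$ or $s_l^{-1}$ according as the last letter is $l^+$ or $l^-$.
Sum over all choices of the middle letters, reduced or not.
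This can only increase the sum, because $\varphi\ge0$.
By \eqref{eq:degree}, the result is
\[
 (2m)^{L-2}\bigl\langle\pi(\mu)^{L-2}\pi(b)\pi(h_l)v,\ \pi(a^{-1}h_i)v\bigr\rangle
 \le(2m\rho)^{L-2}\|v\|^2.
\]
If $i\ne l$, averaging over $h_l$ replaces $\pi(h_l)$ by $\pi(\mu)^n$.
The bound then gains a factor $\rho^n$.
There are $4m$ choices of the two end letters with $i=l$,
and at most $4m^2$ with $i\ne l$. Hence
\[
 \EE_h\Sigma_L\le(4m+4m^2\rho^n)(2m\rho)^{L-2}\|v\|^2
 \le8m(2m\rho)^{L-2}\|v\|^2\qquad(L\ge3).
\]

For $L=2$, the terms with $i\ne l$ contribute at most $4m^2\rho^n\|v\|^2\le4m\rho\|v\|^2$.
The only reduced words with $i=l$ are $i^+i^+$ and $i^-i^-$.
They give $\varphi(h_i^{-1}s_ih_i)$ and $\varphi(h_i^{-1}s_i^{-1}h_i)$.
All the $h_i$ have the same distribution as a single element $h$.
So these terms contribute
\[
 2m\,\EE_h\bigl\langle\pi(\mu)\pi(h)v,\ \pi(h)v\bigr\rangle\le2m\rho\|v\|^2.
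\]
Thus $\EE_h\Sigma_2\le6m\rho\|v\|^2$.

By \eqref{eq:small} and \eqref{eq:degree}, we may assume $8Cd\rho\le1/2$.
Then \eqref{eq:delta} gives
\[
 \EE_h\Delta\le24Cd\rho\|v\|^2+32Cd\|v\|^2\sum_{L\ge3}(8Cd\rho)^{L-2}
 \le(24Cd+512C^2d^2)\,\rho\|v\|^2.
\]
Since $d\le5N$, the right side tends to $0$ with $p$.
So $\Delta\le1$ for some choice of the $h_i$.
\end{proof}

Fix $p<1/C$ and $(h_i)$ as in Lemma~\ref{lem:few}.

\medskip
\noindent\emph{The forest.}
An open edge is \emph{kept} at $\omega$ if no open minimal bad path begins
by traversing it, in either direction.
Let $\cF(\omega)$ be the graph with vertex set $G$ whose edges are the kept edges.
We have $\cF(g\omega)=g\cF(\omega)$.

Every path in $\cF(\omega)$ is good.
Otherwise it would contain an open minimal bad path, whose first edge is not kept.
A path that uses an edge twice is bad, because $\varphi(1)=\|v\|^2\ge1$.
Going twice around a cycle would give such a path.
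Hence $\cF(\omega)$ is a forest. In particular, it has no loops or multiple edges.

\medskip
\noindent\emph{Each color has infinite components.}
Let $\cF_j(\omega)$ be the subforest of color $j$, and let $\deg_j$ be the degree of $1$ in it.
Let $Y_j$ be the event that the component of $1$ in $\cF_j$ is infinite.

A path that begins by traversing $(1,i)$, in either direction,
has a unique translate starting at $1$. That translate has first letter $i^+$ or $i^-$.
Therefore
\[
 \sum_{i\in I}\PP\bigl((1,i)\text{ is open and not kept}\bigr)\le\Delta\le1.
\]
By invariance and \eqref{eq:degree}, we get $\EE\deg_j\ge2(4-1)=6$.
Two distinct kept edges at $1$ form a good path of length $2$.
So any given pair is kept with probability at most $(Cp)^2$. Hence
\[
 \EE\deg_j^2\le2|I_j|p+(2|I_j|Cp)^2\le110\,C^2.
\]

The average degree of a finite tree is less than $2$.
Let each vertex of a finite component of $\cF_j$ distribute its degree evenly
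over that component.
By invariance, the expected amounts sent and received by $1$ are equal.
Thus $\EE(\deg_j1_{\Omega\setminus Y_j})\le2$.
The Cauchy--Schwarz inequality now gives
\[
 16\le\bigl(\EE(\deg_j1_{Y_j})\bigr)^2\le110\,C^2\,\PP(Y_j).
\]
So $\PP(Y_j)>1/N$ for each of the $N$ colors.
After renumbering, we have $\PP(Y_1\cap Y_2)>0$.

\medskip
The action of $G$ may have stabilizers.
The next lemma shows that the forest avoids them.

\begin{lemma}\label{lem:stab}
For almost every $\omega$, no vertex $g\ne1$ in the component of $1$ in
$\cF(\omega)$ satisfies $g\omega=\omega$.
\end{lemma}

\begin{proof}
Fix $g\ne1$ and a path $\gamma$ from $1$ to $g$. There are countably many such pairs.
Let $E$ be the event that $g\omega=\omega$ and $\gamma\subseteq\cF(\omega)$.
Suppose that $\PP(E)>0$.

For $\omega\in E$, the forest $\cF(\omega)$ is invariant under $g$.
So it contains the connected graph $\Theta=\bigcup_{t\in\mathbb Z}g^t\gamma$,
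which does not depend on $\omega$. Thus $\Theta$ is a tree.
The element $g$ acts on $\Theta$ without fixed vertices and preserves the
directions of the edges.
This is impossible on a finite tree, so $\Theta$ is infinite.
Its degrees are bounded, so it contains a path of every length $L$.
That path is good, and it is open on $E$.
Hence $\PP(E)\le(Cp)^L$ for all $L$. This contradicts $Cp<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
For $j=1,2$, declare $\omega$ equivalent to $g^{-1}\omega$ when $g$ lies in the
component of $1$ in $\cF_j(\omega)$.
Since $\cF_j(g^{-1}\omega)=g^{-1}\cF_j(\omega)$, this defines a measure preserving
equivalence relation $S_j$.
By Lemma~\ref{lem:stab}, the map $g\mapsto g^{-1}\omega$ is injective on the component
of $1$ in $\cF(\omega)$, for almost every $\omega$.
So the $S_j$-classes in $Y_j$ are infinite.

\medskip
\noindent\textbf{A free action on a subset.}
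The action of $G$ is ergodic and has infinite orbits, so $\PP$ has no atoms.
Choose $Y\subseteq Y_1\cap Y_2$ with $\PP(Y)=1/q$ for some integer $q$.
By recurrence, the restriction of $S_j$ to $Y$ has infinite classes.
A countable Borel equivalence relation with infinite classes contains the orbit relation
of a Borel bijection with no periodic points \cite[Lemma~23.2]{KM}.
Let $T_j\colon Y\to Y$ be such a bijection for $S_j$. It preserves $\PP$.

Apply a nonempty alternating product of nonzero powers of $T_1$ and $T_2$ to $\omega\in Y$.
Each power of $T_j$ moves the current point to a different point of its $S_j$-class.
So it corresponds to a nonempty path in $\cF_j(\omega)$, starting where the previous one ended.
The colors alternate, so the concatenation does not backtrack.
Since $\cF(\omega)$ is a forest, it ends at a vertex $g\ne1$.
The product sends $\omega$ to $g^{-1}\omega$, which differs from $\omega$ by Lemma~\ref{lem:stab}.
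Thus $T_1$ and $T_2$ generate an essentially free action of $\FF_2$ on $Y$.

\medskip
\noindent\textbf{Passing from $Y$ to $\Omega$.}
Partition $\Omega$ into $q$ sets of measure $1/q$.
By ergodicity, each of them is the image of $Y$ under a measure preserving bijection
that keeps every point in its $G$-orbit.
Transport the action of $\FF_2$ to each set by this bijection.
Together these give the required action on $\Omega$.
\end{proof}

\section{Proof of Proposition \ref{prop:rare}}\label{sec:rare}

In each case we define $B$ and $v$, and then check (R1) and (R2).
Throughout, $g_1,\ldots,g_L$ satisfy the hypothesis of (R2).

\bigskip
\noindent\emph{Generalized Bernoulli shifts.}
Choose $Z_0\subseteq Z$ with $0<\nu(Z_0)<1$.
For a nonempty finite set $A\subseteq X$, put
\[
 B=\{\omega:\omega(x)\in Z_0\text{ for all }x\in A\},\qquad v=1_A.
\]
Then $p=\nu(Z_0)^{|A|}$, which is arbitrarily small since $X$ is infinite.
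We have $\varphi(g)=|gA\cap A|$ and $\|v\|^2=|A|$.
So (R1) holds for any integer $C\ge1/\log(1/\nu(Z_0))$.

The values of $\varphi$ are integers, so the sets $g_1A,\ldots,g_LA$ are disjoint.
The events $g_tB$ are then independent, and their intersection has probability $p^L$.

\medskip
\noindent\emph{Poisson suspensions.}
Choose $A\subseteq X$ with $1\le\eta(A)<\infty$ and $\eta(A)$ large.
Let $B$ be the event that the process has no point in $A$, and let $v=1_A$.
Then $p=e^{-\eta(A)}$, $\varphi(g)=\eta(gA\cap A)$ and $\|v\|^2=\log(1/p)$.
This gives (R1). We have
\[
 \eta\Bigl(\bigcup_tg_tA\Bigr)\ge L\eta(A)-\sum_{t<u}\eta(g_tA\cap g_uA)
 \ge L\eta(A)-L/3.
\]
The intersection of the $g_tB$ is the event that this union contains no point.
Its probability is at most $(e^{1/3}p)^L$. So we may take $C=2$.

\medskip
\noindent\emph{Gaussian actions.}
Let $\Psi(x)$ be the probability that a standard Gaussian variable exceeds $x$.
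We use two elementary bounds:
\begin{equation}\label{eq:tail}
 \Psi(x)\le e^{-x^2/2},\qquad -\Psi'(x)\le(x+1)\Psi(x)\qquad(x\ge0).
\end{equation}
The second holds because $\Psi(x)+\Psi'(x)/(x+1)$ decreases to $0$.

Fix a unit vector $\xi\in H$ and a large number $\ell\ge4$.
Define $z>0$ by $\Psi(z)=e^{-\ell}$, and put
\[
 B=\{W(\xi)>z\},\qquad v=\ell\,\xi\otimes\xi.
\]
Then $p=e^{-\ell}$, $\|v\|=\log(1/p)$ and $\varphi(g)=\ell^2\langle\sigma(g)\xi,\xi\rangle^2$.
This gives (R1).

Let $R$ be the covariance matrix of the variables $W(\sigma(g_t)\xi)$.
Its diagonal entries are $1$, and $|R_{tu}|\le2^{-|t-u|}/\ell$ for $t\ne u$.
So its eigenvalues lie in $[1/2,\kappa]$, where $\kappa=1+2/\ell\le3/2$.
The joint density of these variables at $x\in\mathbb R^L$ is therefore at most
\[
 (2\pi)^{-L/2}\,2^{L/2}\,e^{-|x|^2/(2\kappa)}.
\]
This is $(2\kappa)^{L/2}$ times the density of $L$ independent centered
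Gaussian variables of variance $\kappa$. Hence
\[
 \PP(g_1B\cap\cdots\cap g_LB)\le\bigl(\sqrt3\,\Psi(z/\sqrt\kappa)\bigr)^L.
\]
We have $z-z/\sqrt\kappa\le z/\ell$.
The first bound in \eqref{eq:tail} gives $z^2\le2\ell$, and the second gives
\[
 \log\frac{\Psi(z/\sqrt\kappa)}{\Psi(z)}\le\frac{(z+1)z}{\ell}\le3.
\]
So (R2) holds with $C=35\ge\sqrt3\,e^3$. \qed

\section{Proof of Proposition \ref{prop:gamma}}\label{sec:gamma}

In both cases we find self-adjoint operators $y_n$ with
\begin{equation}\label{eq:y}
 \tau(y_n)=0,\qquad\|y_n\|_2=1,\qquad\sup_n\|y_n\|_4<\infty,\qquad
 \|g\cdot y_n-y_n\|_2\to0\quad(g\in G).
\end{equation}
Each $y_n$ will commute with its translates.
By Taylor's formula, there is $s>0$ such that the unitaries $u_n=e^{isy_n}$ satisfy
$\sup_n|\tau(u_n)|<1$.
They are asymptotically invariant, because
$\|g\cdot u_n-u_n\|_2\le s\|g\cdot y_n-y_n\|_2$.

\medskip
\noindent\emph{Case \textup{(i)}.}
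Since all orbits are infinite, the invariant mean vanishes on finite sets.
So there are nonempty finite sets $E_n\subseteq X$ that eventually avoid each point
and satisfy $|gE_n\,\triangle\,E_n|/|E_n|\to0$ for all $g\in G$.
Choose a self-adjoint $a\in P$ with $\tau(a)=0$ and $\|a\|_2=1$.
Write $a_x$ for its copy at $x\in X$, and put
\[
 y_n=|E_n|^{-1/2}\sum_{x\in E_n}a_x.
\]
The $a_x$ commute and are independent, so \eqref{eq:y} holds.
Each tensor factor of $P^{\otimes X}$ commutes with $u_n$ for large $n$.
Hence the $u_n$ satisfy \eqref{eq:gamma}.

\medskip
\noindent\emph{Case \textup{(ii)}.}
View almost invariant unit vectors of $\sigma\otimes\sigma$ as Hilbert--Schmidt operators $A_n$ on $H$.
The inequality $\bigl\||A|-|A'|\bigr\|_2\le\sqrt2\,\|A-A'\|_2$ of Araki and Yamagami \cite{AY}
shows that the $|A_n|$ are also almost invariant.
Write $|A_n|=\sum_tc_t\,\xi_t\otimes\xi_t$ with $(\xi_t)$ orthonormal, and put
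\[
 y_n=\frac1{\sqrt2}\sum_tc_t\bigl(W(\xi_t)^2-1\bigr).
\]
This formula defines an equivariant isometry from the symmetric Hilbert--Schmidt
operators into $L^2(\Omega)$.
The summands are independent and $\sum_tc_t^2=1$, so the fourth moments are bounded.
Thus \eqref{eq:y} holds.
The $u_n$ lie in the abelian algebra $L^\infty(\Omega)$, so they satisfy \eqref{eq:gamma}. \qed

\end{document}
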